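\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Ques}{Question}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\lm}{\lambda}
\newcommand{\va}{\varphi}
\newcommand{\vr}{\varepsilon}
\newcommand{\oD}{\overline D}
\newcommand{\bom}{\boldsymbol\omega}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\sH}{\mathsf H}
\newcommand{\bJ}{\mathbf J}
\newcommand{\jz}{\langle\zeta\rangle}

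\begin{document}

\title{Non-compactness results for harmonic maps and $H$-systems with a fixed smooth boundary datum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(N,g)$ be a Riemannian manifold with a $2$-form $\beta$, and let $D$ be a disc. We consider the critical points of the conformally invariant functional
\[
E(u)=\frac12\int_D|\nabla u|_g^2+\int_Du^*\beta,\qquad u:\oD\to N,\quad u|_{\pa D}=\gamma .
\]
They include harmonic maps and the solutions of the $H$-system.

We prove that these critical points can bubble while the smooth datum $\gamma$ stays fixed. For each $q\in N$ there is one datum, arbitrarily close to $q$ in $C^\infty$, for which every finite collection of critical spheres through $q$ splits off from some sequence of solutions. No non-degeneracy or stability is assumed. It follows that, for closed $N$, the solutions of bounded energy form a compact set for all smooth data if and only if $N$ has no non-constant critical sphere. We also show that the energy levels of a single Dirichlet problem can accumulate, even for harmonic maps into the round $2$-sphere.
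\end{abstract}

\tableofcontents

\section{Introduction}

Let $(N,g)$ be a smooth Riemannian manifold without boundary and let $\beta$ be a smooth $2$-form on $N$. For maps from a disc $D\subset\C$ of radius one, consider
\begin{equation}\label{functional}
E(u)=\frac12\int_D|\nabla u|_g^2+\int_Du^*\beta .
\end{equation}
By a theorem of Gr\"uter \cite{Gr}, this is the general form of a coercive, conformally invariant integral of quadratic growth in two variables. The Dirichlet problem for its critical points is
\begin{equation}\label{DP}
\tau(u)=Z(\pa_1u,\pa_2u)\quad\text{in }D,\qquad u=\gamma\quad\text{on }\pa D,
\end{equation}
where $\tau$ is the tension field and $g(Z(X,Y),\cdot)=d\beta(\cdot,X,Y)$. For $\beta=0$ the solutions are the harmonic maps. For $N=\R^3$ and $d\beta$ twice the volume form, the equation is the $H$-system
\begin{equation}\label{Hsys}
\Delta u=2\,\pa_1u\wedge\pa_2u .
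\end{equation}
A \emph{bubble} is a non-constant smooth solution $\om:S^2=\C\cup\{\infty\}\to N$ of the equation in \eqref{DP}. Since the work of Sacks and Uhlenbeck \cite{SU} and of Brezis and Coron \cite{BC85}, it is understood that a loss of compactness at bounded energy is accounted for by bubbles. See also \cite{Pa}, and \cite{HW} for the analysis at the boundary.

Bubbles are also a source of multiple solutions. For $N=S^2$, Brezis and Coron \cite{BC83} and Jost \cite{Jo} showed that every non-constant datum has two harmonic extensions. The analogous result for \eqref{Hsys}, with small non-constant data, is in \cite{BC84}. Constant data have only the constant solution, by Lemaire \cite{Le} and Wente \cite{We}. Recently Guo, Huang, Huang, Lin and Wei \cite{GHHLW} answered a question of Brezis \cite{Br} by showing that the standard parametrization of a circle of latitude has exactly two harmonic extensions. Minimizers in further homotopy classes were studied by Soyeur \cite{So}, Qing \cite{Qi} and Kuwert \cite{Ku}. However, maps into $S^2$ in infinitely many classes have unbounded energy. So these results do not decide the following basic question about the sets
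\[
\cM_C(\gamma)=\Big\{u\in C^\infty(\oD,N):\ u\text{ solves \eqref{DP}},\ \int_D|\nabla u|_g^2\le C\Big\}.
\]

\begin{Ques}\label{Q1}
Let $\gamma\in C^\infty(\pa D,N)$ and $C>0$ be fixed. Can a sequence in $\cM_C(\gamma)$ bubble? For which closed targets is $\cM_C(\gamma)$ always compact?
\end{Ques}

The restriction to $D$ of a concentrating bubble is not an example, because its boundary values vary. A second question is the version with boundary of the conjecture of Simon and Lin \cite{Lin}, which asserts that the energies of harmonic spheres in a closed real-analytic manifold form a discrete set. See \cite{Ru,Loc} for recent work on that conjecture.

\begin{Ques}\label{Q2}
Let $N$ be closed and real-analytic, for instance the round $2$-sphere, let $\beta=0$, and let $\gamma$ be smooth. Does $E$ take only finitely many values on $\cM_C(\gamma)$?
\end{Ques}

The closest earlier results concern \eqref{Hsys} with boundary data that tend to zero. Isobe \cite{Is} analyzed the concentration of the large solutions in this limit. Chanillo and Malchiodi \cite{CM} realized any finite union of unit spheres through the origin as a limit of solutions, by choosing data that concentrate at points of $\pa D$. In these works the datum changes along the sequence, and the gluing uses the non-degeneracy of the bubble of degree one. In a general target the bubbles may be degenerate, and there are obstructions to gluing them \cite{Ru}. For the Yamabe equation, the analogue of Question \ref{Q1} is Schoen's compactness conjecture, which holds up to dimension $24$ and fails from dimension $25$ on \cite{KMS,Bre,BrMa}. We know of no answer to Question \ref{Q1} or \ref{Q2} in the literature, even for $N=S^2$.

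Our first result says that bubbling does occur with a fixed datum, and that every bubble can appear. We fix a proper smooth embedding $N\subset\R^L$, which need not be isometric.

\begin{Thm}\label{main}
Let $q\in N$, and let $\mathcal U$ be a neighborhood of the constant map $q$ in $C^\infty(\pa D,N)$. There exist $\gamma\in\mathcal U$, a point $p\in\pa D$ with $\gamma(p)=q$, and a smooth solution $u$ of \eqref{DP} with the following property. For every $K\ge1$ and all bubbles $\om^1,\dots,\om^K$ with $\om^j(\infty)=q$, there are solutions $u_n\in C^\infty(\oD,N)$ of \eqref{DP} with this same $\gamma$, points $\xi_n^j\in D$ tending to $p$, and scales $\lm_n>0$ such that:
\begin{itemize}
\item[$(1)$] $\lm_n/\dist(\xi_n^j,\pa D)\to0$, and $\lm_n/|\xi_n^i-\xi_n^j|\to0$ for $i\ne j$;
\item[$(2)$] in $H^1\cap L^\infty(D,\R^L)$,
\[
u_n-u-\sum_{j=1}^K\Big(\om^j\Big(\frac{\cdot-\xi_n^j}{\lm_n}\Big)-q\Big)\longrightarrow0;
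\]
\item[$(3)$] $E(u_n)\to E(u)+\sum_jE(\om^j)$ and $\sup_D|\nabla u_n|\to\infty$.
\end{itemize}
\end{Thm}

\begin{Rem}
\begin{itemize}
\item[(1)] The bubbles may be unstable, degenerate or branched, and they may be null-homotopic. For example, the theorem applies to harmonic maps into every round sphere $S^m$, $m\geq2$.
\item[(2)] By conformal invariance, $D$ can be replaced by any smooth, bounded, simply connected planar domain.
\end{itemize}
\end{Rem}

This gives a complete answer to Question \ref{Q1}. The implication (a)$\Rightarrow$(b) below is the classical one.

\begin{Cor}\label{iff}
For closed $N$ the following are equivalent:
\begin{itemize}
\item[{\rm(a)}] there is no bubble;
\item[{\rm(b)}] $\cM_C(\gamma)$ is compact in $C^\infty(\oD,N)$ for every smooth $\gamma$ and every $C>0$.
\end{itemize}
\end{Cor}

Our second result concerns the energy levels.

\begin{Thm}\label{main2}
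Let $\mathcal F$ be an at most countable family of bubbles with $\om(\infty)=q$ and $d\om(\infty)\ne0$. The datum in Theorem \ref{main} can be chosen so that, for $K=1$ and each $\om\in\mathcal F$, the corresponding sequence also satisfies
\[
E(u_n)<E(u)+E(\om)\qquad\text{for all }n .
\]
In particular, $E(u)+E(\om)$ is an accumulation point of the set of energies of the solutions of \eqref{DP}.
\end{Thm}

\begin{Rem}
\begin{itemize}
\item[(1)] Every bubble satisfies $d\om(\infty)\neq0$ after a M\"obius reparametrization. So the answer to Question \ref{Q2} is negative for every target that carries a non-constant harmonic sphere.
\item[(2)] Our datum is flat at $p$ and is not real-analytic. We make no claim about real-analytic data, or about the conjecture of Simon and Lin itself.
\end{itemize}
\end{Rem}

For the two classical problems we obtain the following.

\begin{Cor}\label{classical}
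\begin{itemize}
\item[$(1)$] There is a smooth $\gamma:\pa D\to S^2$ such that every homotopy class of extensions of $\gamma$ contains a non-compact sequence of harmonic maps of bounded energy. For one harmonic extension $u$, the energies of the harmonic extensions accumulate at $E(u)+4\pi k$ for every integer $k\ge1$.
\item[$(2)$] There is a smooth $\gamma:\pa D\to\R^3$, with a solution $u$ of \eqref{Hsys}, such that for every finite union $\Sigma$ of unit spheres through the origin, $u(\oD)\cup\Sigma$ is a Hausdorff limit of images of solutions with boundary value $\gamma$. The energies of the solutions accumulate at $E(u)+4\pi k/3$ for every integer $k\ge1$.
\end{itemize}
\end{Cor}

We now describe the proof. Section \ref{sec:pre} replaces \eqref{DP} by a system for $\R^L$-valued maps. In Section \ref{sec:glue} we attach bubbles to a small solution at points where it vanishes to a high order. No boundary condition is imposed at this stage. Unique continuation then removes every obstruction, at the cost of a small error in the boundary values.

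In Section \ref{sec:datum} we build the datum as an infinite sum of terms, each of which is responsible for one solution. This device is due to Berti and Malchiodi \cite{BM} for the Yamabe equation, and was used for smooth metrics by Brendle \cite{Bre}. Here the terms are harmonic functions, so they cannot have disjoint supports, and they interact through the equation. We solve three infinite families of conditions by one fixed point argument:
\begin{itemize}
\item the small solution is flat at $p$, which is what allows a $C^\infty$ datum;
\item the solution used in the $n$-th gluing vanishes to high order at the gluing points;
\item the boundary error of the $n$-th gluing is cancelled exactly.
\end{itemize}
The corollaries are proved in Section \ref{sec:cor}. Two technical proofs are placed in the Appendix.

\section{Preliminaries}\label{sec:pre}

\subsection{Transferring the problem to $\R^L$}

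After translations we may assume
\[
D=\{z\in\C:|z-1|<1\},\qquad p=0,\qquad q=0\in\R^L .
\]
Let $\Pi:\mathcal O\to N$ be a smooth retraction of an open neighborhood of $N$, and assume that it is a submersion. For $N$-valued maps, the equation in \eqref{DP} reads $\Delta u=\mathcal A(u)$. Here $\mathcal A(u)$ is $Z(\pa_1u,\pa_2u)$ plus the trace along $u$ of the Hessian of the embedding. For an $\mathcal O$-valued map $w$ and $u=\Pi\circ w$, the chain rule gives
\[
\tau(u)-Z(\pa_1u,\pa_2u)=d\Pi_w(\Delta w)+\mathcal B(w).
\]
Both $\mathcal A(\Pi\circ w)$ and $\mathcal B(w)$ have the form
\begin{equation}\label{form}
A(w)(\pa_1w,\pa_1w)+A(w)(\pa_2w,\pa_2w)+A'(w)(\pa_1w,\pa_2w),
\end{equation}
where $A$ and $A'$ are smooth families of bilinear maps and $A'$ is skew. Choose a smooth family of right inverses $(d\Pi_w)^\dagger$ of $d\Pi_w:\R^L\to T_{\Pi(w)}N$, and put
\[
Q(w)=\mathcal A(\Pi\circ w)-(d\Pi_w)^\dagger\big(d\Pi_w\mathcal A(\Pi\circ w)+\mathcal B(w)\big).
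\]
This is again of the form \eqref{form}, so the system
\begin{equation}\label{S}
\Delta w=Q(w)
\end{equation}
is conformally invariant. It has two further properties.
\begin{itemize}
\item If an $\mathcal O$-valued map $w$ solves \eqref{S}, then $\Pi\circ w$ solves the equation in \eqref{DP}. Indeed, $d\Pi_wQ(w)=-\mathcal B(w)$.
\item Every bubble solves \eqref{S}. Indeed, $\Delta\om=\mathcal A(\om)$ and $d\Pi_\om(\Delta\om)+\mathcal B(\om)=0$.
\end{itemize}
After shrinking $\mathcal O$ we extend $\Pi$ (as an $\R^L$-valued map), the tensors $\Pi^*g$ and $\Pi^*\beta$, and the coefficients of $Q$ smoothly to $\R^L$. For $\R^L$-valued maps, $E$ denotes the functional \eqref{functional} formed with $\Pi^*g$ and $\Pi^*\beta$. Thus $E(w)=E(\Pi\circ w)$ for $\mathcal O$-valued $w$, and the $\mathcal O$-valued solutions of \eqref{S} are critical points of $E$.

We write $V_w$ for the linearization of $Q$ at $w$. For $w$ with values in a bounded set,
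\begin{equation}\label{V}
|V_w\va|\le C\big(|\nabla w||\nabla\va|+|\nabla w|^2|\va|\big).
\end{equation}

\subsection{Function spaces and small solutions}

From now on a \emph{solution} is a map $w\in C^1(\oD,\R^L)$ that satisfies \eqref{S} in $D$ in the sense of distributions. We use the $L^p$ and Schauder estimates for the Laplacian \cite{GT} freely. They show that a solution is smooth in $D$, and smooth on $\oD$ if its boundary values are smooth. The interior estimates, applied to the linear system satisfied by a difference of solutions, give
\begin{equation}\label{interior}
\|w-v\|_{C^k(D')}\le C_{k,D'}\|w-v\|_{C^1(\oD)},\qquad D'\Subset D,
\end{equation}
for solutions $v,w$ with $C^1$-norm at most $1$. We set
\[
|f|_n=\sum_{l=0}^n\Big(\sup_D|\nabla^lf|+[\nabla^lf]_{C^{0,1/2}(\oD)}\Big).
\]
Let $\sH f$ be the harmonic function with the same boundary values as $f$. Let $G$ be the inverse of $\Delta$ with zero boundary values.

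\begin{Lem}\label{small}
There is $\delta_1>0$ such that every harmonic $h:\oD\to\R^L$ with $|h|_1\le\delta_1$ determines a solution $w[h]=h+r[h]$, with $r[h]=0$ on $\pa D$, and the following hold:
\begin{itemize}
\item[$(1)$] $w[0]=0$ and $|w[h]-w[h']|_1\le2|h-h'|_1$;
\item[$(2)$] for each $n\ge1$ there is a non-decreasing function $\Phi_n$ with $|r[h]|_{n+1}\le\Phi_n(|h|_n)\,|h|_n^2$.
\end{itemize}
\end{Lem}

\begin{proof}
We have $|Gf|_1\le C\|f\|_{L^\infty}$. For small $\delta_1$, the map $w\mapsto h+GQ(w)$ is therefore a contraction of $\{|w|_1\le2\delta_1\}$ with constant $1/2$. This gives $w[h]$ and (1). The Schauder estimate gives
\[
|r[h]|_{n+1}\le C_n|Q(w)|_{n-1}\le C(n,|w|_n)\,|w|_n^2,\qquad w=w[h].
\]
Since $|w|_1\le2|h|_1$ and $|w|_n\le|h|_n+|r[h]|_n$, part (2) follows by induction.
\end{proof}

The gain of one derivative in (2) is essential in Section \ref{sec:datum}.

We now fix $\delta_0\in(0,1)$ so small that the closed ball of radius $2\delta_0$ about $0$ lies in $\mathcal O$, and such that all solutions $v,w$ with $C^1$-norm at most $\delta_0$ satisfy
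\begin{gather}
|V_v\va|\le\tfrac1{40}\big(|\va|+|\nabla\va|\big),\label{delta-a}\\
\|(w-v)-\sH(w-v)\|_{C^1(\oD)}\le\|\sH(w-v)\|_{W^{1,4}(D)} .\label{delta-b}
\end{gather}
To see that \eqref{delta-b} can be arranged, note that the function on its left is $G(Q(w)-Q(v))$. Its $C^1$-norm is at most $C\|Q(w)-Q(v)\|_{L^4}\le C\delta_0\|w-v\|_{W^{1,4}}$, and the claim follows by absorption.

\subsection{Jets of solutions}

Write $\pa=\pa/\pa z$. For $\R^L$-valued $f$ put $J_0f=f$ and $J_kf=2\pa^kf$ for $k\ge1$. If $F$ is holomorphic and $k\geq1$, then $J_k\real F=F^{(k)}$. We say that $f$ \emph{vanishes to order $m$} at a point if its derivatives of order less than $m$ vanish there. It is \emph{flat} there if this holds for all $m$.

\begin{Lem}\label{jets}
Let $w$ be a solution that is smooth in a neighborhood of $z_0$ in $\oD$. If $J_kw(z_0)=0$ for $0\le k<m$, then $w$ vanishes to order $m$ at $z_0$.
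\end{Lem}

\begin{proof}
Otherwise, let $P$ be the first non-zero homogeneous term of the Taylor series of $w$ at $z_0$. Its degree $k$ satisfies $1\le k<m$. We have $Q(w)=O(|z-z_0|^{2k-2})$ and $2k-2>k-2$, so $P$ is harmonic. Hence $P=\real\big(J_kw(z_0)(z-z_0)^k/k!\big)=0$, a contradiction.
\end{proof}

\section{The gluing framework}\label{sec:glue}

\subsection{Two right inverses}

Let $\jz=(1+|\zeta|^2)^{1/2}$. Let $X_\mu\subset C^1(\C,\R^L)$ and $Y_\mu\subset L^\infty_{loc}(\C,\R^L)$ be the Banach spaces defined by the norms
\[
\|\va\|_{X_\mu}=\sup\jz^{-\mu}\big(|\va|+\jz|\nabla\va|\big),\qquad\|f\|_{Y_\mu}=\|\jz^{2-\mu}f\|_{L^\infty}.
\]
The first lemma takes the place of a non-degeneracy assumption. It belongs to the circle of ideas of \cite{LM}, and is proved in Appendix \ref{app:core}.

\begin{Lem}\label{core}
Let $\om$ be a bubble. For every sufficiently large integer $M$, and $\mu=M-\frac32$, there is a bounded linear map $S:Y_\mu\to X_\mu$ with $(\Delta-V_\om)Sf=f$.
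\end{Lem}

The second lemma deals with the small solution. Given integers $K,m\ge1$ and $0<y<1/K$, put
\[
\xi^j=jy\quad(1\le j\le K),\qquad\varrho(z)=\min_j|z-\xi^j|,\qquad W(z)=\prod_{j=1}^K(z-\xi^j)^m .
\]
Let $Y_W$ be the space of $f:D\to\R^L$ with $\|f\|_W=\|f/W\|_{L^\infty}<\infty$. What matters in the lemma is that the smallness required of $v$ does not depend on $K$ or $m$.

\begin{Lem}\label{outer}
There is $y_0(K,m)>0$ such that the following holds for $y<y_0$. For every solution $v$ with $\|v\|_{C^1}\le\delta_0$ there is a linear map $T_v:Y_W\to C^{1,3/4}(\oD,\R^L)$ with $(\Delta-V_v)T_vf=f$ and
\[
|T_vf|+\varrho|\nabla T_vf|\le C\varrho^{m+1}\|f\|_W,\qquad\|T_vf\|_{C^{1,3/4}}\le C\|f\|_W .
\]
The constant $C$ depends only on $K$, $m$ and, if $K>1$, on $y$.
\end{Lem}

\begin{proof}
We first construct $T_0$. Let $\|f\|_W\le1$. As in \cite{HaWi}, we conjugate the Cauchy transform by a polynomial. The function
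\[
I(z)=\frac1{4\pi}\int_D\frac{f(z')}{W(z')(z-z')}\,dA(z')
\]
satisfies $|I|\le\frac12$, and its $C^{0,3/4}$-norm is bounded by an absolute constant. Let $\kappa(z)=(z-1)/(z+1)$, so that $|\kappa|\le1$ for $\real z\ge0$. Put
\[
F(z)=W(z)\big(I(z)-I(0)-P(\kappa(z/y))\big).
\]
Here $P$ is the polynomial of degree at most $K-2$, with coefficients in $\R^L$, determined by
\begin{equation}\label{periods}
\real\int_{\xi^j}^{\xi^{j+1}}F(x)\,dx=0,\qquad1\le j<K .
\end{equation}
For $K=1$ we take $P=0$.

After the substitution $x=yt$, conditions \eqref{periods} form a square linear system for $P$ whose matrix does not depend on $y$. This matrix is invertible. Indeed, $W$ has constant sign on each of the $K-1$ open intervals, and $\kappa$ is increasing on the positive axis, so each component of a polynomial in the kernel has $K-1$ distinct zeros. The right-hand side of the system is $O(y^{3/4})$. Hence $|F|\le2|W|$ on $D$ for small $y$.

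Since $\bar\pa F=f/4$ is real, the form $\real(F\,dz)$ is closed. Define $T_0f=\va=2\real\int_y^zF\,dz$. Then $\pa\va=F$, so $\Delta\va=f$ and $|\nabla\va|\le4|W|$. By \eqref{periods}, $\va(\xi^j)=0$ for every $j$.

Let $z'$ lie on the segment from $z$ to a nearest point among the $\xi^j$. For every $j$ we have $|z'-\xi^j|\le2|z-\xi^j|$, and therefore
\begin{equation}\label{primitive}
|\va(z)|\le4\cdot2^{Km}\varrho(z)|W(z)| .
\end{equation}
If $\varrho(z)>2^{-Km}$, we use instead
\[
|z'-\xi^j|\le\varrho(z)+Ky\le(1+K2^{Km}y)|z-\xi^j| .
\]
For small $y$ this gives $|W(z')|\le2|W(z)|$, so that $|\va(z)|\le16|W(z)|$. In both cases $|\va|+|\nabla\va|\le20|W|$.

By \eqref{delta-a}, the operator $V_vT_0$ has norm at most $1/2$ on $Y_W$. We set $T_v=T_0(1-V_vT_0)^{-1}$. The stated bounds follow from \eqref{primitive} and the formula for $F$.
\end{proof}

\subsection{Gluing without non-degeneracy conditions}

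A \emph{configuration} is a finite list $\bom=(\om^1,\dots,\om^K)$ of bubbles with $\om^j(\infty)=0$. For each configuration we fix an integer $M=M(\bom)\ge12$ for which Lemma \ref{core} holds for every $\om^j$. We put $\mu=M-\frac32$, and we use Lemma \ref{outer} with $m=M-1$.

If $K=1$, let $\chi_1\equiv1$. If $K>1$, let $\chi_j=\chi((\cdot-\xi^j)/y)$, where $\chi$ is a fixed cut-off function equal to $1$ on $B_{1/4}$ and supported in $B_{1/3}$. For $0<\lm<y$ set
\[
\om_\lm(z)=\sum_j\chi_j(z)\,\om^j\Big(\frac{z-\xi^j}\lm\Big),\qquad\sigma=(\lm^2+\varrho^2)^{1/2}.
\]
On $D$ we have $\lm\le\sigma\le3$ and
\begin{equation}\label{tail}
|\om_\lm|+\sigma|\nabla\om_\lm|\le C(\bom)\,\lm/\sigma .
\end{equation}
For $\Lambda>0$ let $\cS=\cS(\bom,y,\Lambda)$ be the set of solutions $v$ with
\[
\|v\|_{C^1}\le\delta_0,\qquad v(\xi^j)=0\ \text{ for all }j,\qquad|\nabla v|\le\Lambda\varrho^{M-1}.
\]
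This is a closed subset of $C^1(\oD,\R^L)$ that contains $0$. Its elements satisfy $|v|\le\Lambda\varrho^M$.

\begin{Prop}\label{glue}
Fix $\bom$, $\Lambda$ and $y<y_0(K,M-1)$. For all sufficiently small $\lm$ there is a continuous map $\cS\ni v\mapsto\psi_\lm(v)\in C^1(\oD,\R^L)$ such that
\[
U=v+\om_\lm+\psi_\lm(v)
\]
is an $\mathcal O$-valued solution, and
\begin{equation}\label{psi}
|\psi_\lm(v)|+\sigma|\nabla\psi_\lm(v)|\le C\lm\sigma^\mu,\qquad\|\psi_\lm(v)\|_{C^{1,3/4}}\le C\lm .
\end{equation}
The constant $C$ depends only on $\bom$, $\Lambda$ and, if $K>1$, on $y$.
\end{Prop}

\begin{proof}
All constants below have the stated dependence. On $D$ we use the norms
\[
\|\va\|_X=\sup\sigma^{-\mu}\big(|\va|+\sigma|\nabla\va|\big),\qquad\|f\|_Y=\|\sigma^{2-\mu}f\|_{L^\infty}.
\]
Note that $\sigma^{M-3}\le2\sigma^{\mu-2}$. With $U_0=v+\om_\lm$, the equation for $\psi$ is
\begin{equation}\label{eqpsi}
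(\Delta-V_{U_0})\psi=R+\mathcal N(\psi),
\end{equation}
where $R=Q(U_0)-\Delta U_0$ and $\mathcal N(\psi)=Q(U_0+\psi)-Q(U_0)-V_{U_0}\psi$.

\emph{Step 1: the error terms.} Let $D_0=D$ if $K=1$, and $D_0=\bigcup_jB_{y/4}(\xi^j)$ if $K>1$. On $D_0$ both $v$ and $\om_\lm$ solve \eqref{S}, so that
\[
|R|\le C\big(|v||\nabla\om_\lm|^2+|\nabla v||\nabla\om_\lm|+|\om_\lm||\nabla v|^2\big)\le C\lm\sigma^{M-3}.
\]
On $D\setminus D_0$ the map $\om_\lm$ is $O(\lm)$ in $C^2$, and $\sigma\ge y/4$. Hence $\|R\|_Y\le C\lm$. The same comparison of coefficients gives
\[
|(V_{U_0}-V_{\om_\lm}-V_v)\va|\le C\lm\sigma^{M-3}\big(|\va|+\sigma|\nabla\va|\big),
\]
and therefore
\begin{equation}\label{split}
\|V_{U_0}-V_{\om_\lm}-V_v\|_{X\to Y}\le C\lm .
\end{equation}
If $\|\psi\|_X\le1$, then $U_0+\psi$ is bounded and $|\nabla(U_0+\psi)|\le C/\sigma$. The second derivative of $Q$ at this map, in the directions $\va$ and $\va'$, is then bounded by $C\sigma^{2\mu-2}\|\va\|_X\|\va'\|_X$. So, on the unit ball of $X$,
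\begin{equation}\label{quad}
\|\mathcal N(\psi)-\mathcal N(\psi')\|_Y\le C\big(\|\psi\|_X+\|\psi'\|_X\big)\|\psi-\psi'\|_X .
\end{equation}

\emph{Step 2: an approximate right inverse.} Let $\|f\|_Y\le1$. Let $f_j$ equal $f$ on $D\cap\supp\chi_j$ and vanish elsewhere in $\C$. Applying Lemma \ref{core} for $\om^j$ in the variable $\zeta=(z-\xi^j)/\lm$, we obtain $\va_j$ on $\C$, linear in $f$, with
\[
\big(\Delta-V_{\om^j((\cdot-\xi^j)/\lm)}\big)\va_j=f_j,\qquad|\va_j|+\sigma_j|\nabla\va_j|\le C\sigma_j^\mu .
\]
Here $\sigma_j=(\lm^2+|z-\xi^j|^2)^{1/2}$, which equals $\sigma$ on $\supp\chi_j$. Both $\va_j$ and $\Delta\va_j$ are bounded on $B_3(\xi^j)$, so $\va_j$ is bounded in $C^{1,3/4}(\oD)$. Put
\[
\va'=\sum_j\chi_j\va_j,\qquad f'=f-(\Delta-V_{\om_\lm}-V_v)\va' .
\]
On $D_0$ we have $f'=V_v\va'$, which is $O(\varrho^{M-1})$ by \eqref{V}. On $D\setminus D_0$ the function $f'$ is bounded. Thus $\|f'\|_W\le C$. Define
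\[
\va''=T_vf',\qquad\mathcal Pf=\va'+\va''.
\]
Then $\mathcal P$ is bounded from $Y$ to $X$ and to $C^{1,3/4}$, and
\[
(\Delta-V_{\om_\lm}-V_v)\mathcal Pf=f-V_{\om_\lm}\va''.
\]
By \eqref{V}, \eqref{tail} and Lemma \ref{outer}, we have $|V_{\om_\lm}\va''|\le C\lm\sigma^{M-3}$. Together with \eqref{split}, this gives
\[
(\Delta-V_{U_0})\mathcal P=1-\mathcal R,\qquad\|\mathcal R\|_{Y\to Y}\le C\lm .
\]

\emph{Step 3: the nonlinear equation.} With $\psi=\mathcal Pf$, equation \eqref{eqpsi} becomes
\[
f=\mathcal Rf+R+\mathcal N(\mathcal Pf).
\]
By Steps 1 and 2, for small $\lm$ the right-hand side is a contraction with constant $1/2$ of a ball $\{\|f\|_Y\le C\lm\}$, uniformly in $v\in\cS$. Its fixed point gives $\psi_\lm(v)$ and \eqref{psi}.

Suppose that $v_k\to v$ in $\cS$. By \eqref{interior} the convergence is smooth near each $\xi^j$, where all these maps vanish to order $M$. Hence $\sup\varrho^{1-M}|\nabla(v_k-v)|\to0$. It follows that $V_{v_k}\to V_v$ as operators from $C^1(\oD)$ to $Y_W$. So the contraction depends continuously on $v$, and so does its fixed point.

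Finally, where $\varrho\le\lm^{1/4}$ the distance from $U$ to the compact set $\bigcup_j\om^j(S^2)\subset\mathcal O$ is $o(1)$. Elsewhere $|U|\le\delta_0+o(1)$. Thus $U$ is $\mathcal O$-valued for small $\lm$.
\end{proof}

For Theorem \ref{main2} we must compare $U$ with the small solution that has the same boundary values. The computation is given in Appendix \ref{app:energy}.

\begin{Prop}\label{energy}
Let $\bom=(\om)$ with $d\om(\infty)\ne0$, and let $\Lambda>0$. There is $y_*(\om,\Lambda)>0$ such that, for each $y<y_*$ and all sufficiently small $\lm$, the following holds. If $v\in\cS$, if $U$ is given by Proposition \ref{glue}, and if $w$ is a solution with $\|w\|_{C^1}\le\delta_0$ and $w=U$ on $\pa D$, then
\[
E(U)<E(w)+E(\om).
\]
\end{Prop}

\section{The non-compactness caused by the boundary datum}\label{sec:datum}

\subsection{Some basic facts}

We need harmonic functions with prescribed jets. The function $\theta(z)=\exp(-z^{-1/2})$ is holomorphic for $\real z>0$. On the closed half-plane it is smooth, it has bounded derivatives, and it is flat at $0$. Moreover,
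\[
|z|^l\,|\pa^l(1-\theta)(z)|\le C_l\min\{1,|z|^{-1/2}\}.
\]

\emph{Jets at the boundary point.} Following the proof of the Borel--Ritt theorem \cite{Ri}, put
\[
p_{n,\rho}(z)=\frac{z^n}{n!}\big(1-\theta(z/\rho)\big),\qquad0<\rho<1 .
\]
Its Taylor series at $0$ is $z^n/n!$. On $D$, its derivatives of order at most $n-1$ are $O(\rho^{1/2})$, and its $n$-th derivative is bounded independently of $\rho$. By interpolation,
\begin{equation}\label{borel}
|p_{n,\rho}|_{n-1}\le C_n\rho^{1/4}.
\end{equation}

\emph{Jets at the gluing points.} Fix $K$ and $M$, and let $\mathbb T=(\R^L\times(\C^L)^{M-1})^K$. For $0<y<1/K$ define
\[
\bJ_yf=\big(y^mJ_mf(jy)\big)_{1\le j\le K,\ 0\le m<M}\in\mathbb T .
\]
By Hermite interpolation there are functions $g_{jm}$, each the product of $\theta$ and a polynomial in $(z-1)/(z+1)$, with
\[
g_{jm}^{(l)}(j')=\delta_{jj'}\delta_{ml}\qquad\text{for }1\le j'\le K,\ 0\le l<M .
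\]
For $t\in\mathbb T$ put $\Theta_yt=\real\sum_{j,m}t_{jm}\,g_{jm}(\cdot/y)$. This function is harmonic, smooth on $\oD$ and flat at $0$. It satisfies
\begin{equation}\label{Theta}
\bJ_y\Theta_yt=t,\qquad|\Theta_yt|_{n-1}\le C\,y^{-n+1/2}\,|t| .
\end{equation}
If $f$ is smooth on $\oD$ and flat at $0$, and if $n\ge M$, Taylor's formula gives
\begin{equation}\label{flat}
|\bJ_yf|\le C\,y^{n+1/2}\,|f|_n .
\end{equation}
The constants in \eqref{Theta} and \eqref{flat} depend only on $K$, $M$ and $n$. Thus the jets of a flat function at the points $jy$ can be cancelled at a cost $O(y)$ in the norm $|\cdot|_{n-1}$.

We also use two classical theorems. A continuous self-map of a non-empty compact convex subset of a Hausdorff locally convex space has a fixed point \cite{Ty}. A continuous map from a non-empty closed subset of a metric space into a convex subset of a normed space extends continuously to the whole space, with values in the same convex set \cite{Du}.

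\subsection{The choice of the parameters}

If there is no bubble with $\om(\infty)=q$, there is nothing to prove. Otherwise, choose a countable set $\mathcal L$ of configurations that contains $\mathcal F$ and that, for each $K$, is $C^1(S^2)$-dense among the configurations of length $K$.

Fix $n_0$ so large that $\mathcal U$ contains a $C^{n_0}$-neighborhood of $q$, and that $M(\bom)\le n_0$ for some $\bom\in\mathcal L$. We can then choose a sequence $(\bom_n)_{n>n_0}$ in $\mathcal L$, in which every member of $\mathcal L$ occurs infinitely often, with
\[
M_n:=M(\bom_n)\le n-1 .
\]
We write $\mathbb T_n$, $\bJ_n$ and $\Theta_n$ for the objects above, formed with the length of $\bom_n$, with $M_n$, and with a number $y_n$ still to be chosen.

We look for the datum among the boundary values of
\begin{equation}\label{h}
h=\sum_{k\ge1}\real(s_kp_k)+\sum_{n>n_0}\Theta_nt_n,
\end{equation}
where $s_k\in\C^L$, $t_n\in\mathbb T_n$, $|s_k|\le s_k^*$ and $|t_n|\le t_n^*$. For $k\le n_0$ we take $p_k=z^k/k!$ and $s_k^*=\vr$. For $n>n_0$ we take $p_n=p_{n,\rho_n}$, and we shall arrange that
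\begin{equation}\label{budget}
s_n^*|p_n|_{n-1}\le2^{-n-1}\vr,\qquad\sup_{|t|\le t_n^*}|\Theta_nt|_{n-1}\le2^{-n-1}\vr .
\end{equation}
Under \eqref{budget}, the series \eqref{h} converges in $C^\infty(\oD)$, uniformly in the coefficients. Also $|h|_{n_0}\le C_0\vr$, where $C_0$ depends only on $n_0$.

We fix $\vr>0$ so small that $(C_0+1)\vr\le\min\{\delta_1,\delta_0/2\}$, and such that $|h|_{n_0}\le C_0\vr$ implies $\Pi\circ h|_{\pa D}\in\mathcal U$ and
\begin{equation}\label{low}
|J_kr[h](0)|\le\vr\qquad\text{for }k\le n_0 .
\end{equation}
The last condition can be met because the bound in Lemma \ref{small}(2) is quadratic.

Now let $n>n_0$, and suppose that all choices with index less than $n$ have been made. The bounds below hold for any later choices that respect \eqref{budget}.

\emph{(i) Choice of $s_n^*$ and $\rho_n$.} Let $h_{<n}$ be the sum of the terms of \eqref{h} with index less than $n$. Put $H_n=\sup|h_{<n}|_n+\vr$, where the supremum is over the allowed coefficients. Then $|h|_{n-1}\le H_n$, and Lemma \ref{small} gives
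\[
|r[h]|_n\le R_n:=\Phi_{n-1}(H_n)H_n^2 .
\]
Set $s_n^*=2R_n$, so that
\begin{equation}\label{high}
|J_nr[h](0)|\le s_n^* .
\end{equation}
By \eqref{borel} we can choose $\rho_n$ so that the first inequality in \eqref{budget} holds. With $F_n=H_n+s_n^*|p_n|_n+R_n$ and $\Lambda_n=H_n+R_n+1$, we have
\begin{equation}\label{apriori}
|w[h]-\Theta_nt_n|_n\le F_n,\qquad|w[h]|_{n-1}\le\Lambda_n-1 .
\end{equation}
Neither $F_n$ nor $\Lambda_n$ depends on $y_n$.

\emph{(ii) Choice of $y_n$ and $t_n^*$.} Let $C_n$ be a constant that is valid in \eqref{Theta} and \eqref{flat}, and put
\[
t_n^*=(C_nF_n+1)\,y_n^{n+1/2}.
\]
The left side of the second inequality in \eqref{budget} is at most $C_n(C_nF_n+1)y_n$. Choose $y_n$ so small that this inequality holds, that Proposition \ref{glue} applies, and that all gluing points lie in $(0,1/n)$. If $\bom_n=(\om)$ with $\om\in\mathcal F$, we also require $y_n<y_*(\om,\Lambda_n)$. Put $\cS_n=\cS(\bom_n,y_n,\Lambda_n)$.

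\emph{(iii) Choice of the allowed boundary errors.} Let $\cE_n$ be the set of harmonic maps $e:\oD\to\R^L$ with $\|e\|_{C^{1,3/4}}\le\eta_n$. It is convex, and compact in the norm $|\cdot|_1$. We take $\eta_n>0$ so small that $|e|_1\le\vr$ on $\cE_n$. By Lemma \ref{small}(1) and \eqref{interior}, we can decrease $\eta_n$ so that, for all allowed $h$ and all $e\in\cE_n$, the difference $d=w[h]-w[h-e]$ satisfies
\begin{equation}\label{diff}
|d|_1\le\frac1n,\qquad|\bJ_nd|\le y_n^{n+1/2},\qquad|\nabla d-\mathcal T_j\nabla d|\le|z-jy_n|^{M_n-1}\ \text{ on }D .
\end{equation}
Here $\mathcal T_j$ is the Taylor polynomial of degree $M_n-2$ at $jy_n$, and the last bound is required at every gluing point.

\emph{(iv) Choice of $\lm_n$.} Apply Proposition \ref{glue} to $(\bom_n,\Lambda_n,y_n)$. We write $\hat\om_n$ and $\psi_n$ for $\om_\lm$ and $\psi_\lm$ at $\lm=\lm_n$. With $y_n$ fixed, the boundary values of $\hat\om_n+\psi_n(v)$ are $O(\lm_n)$ in $C^{1,3/4}$, uniformly for $v\in\cS_n$. Choose $\lm_n\le y_n^3$ so small that
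\[
\Gamma_n(v):=\sH\big(\hat\om_n+\psi_n(v)\big)\in\cE_n,\qquad\|\psi_n(v)\|_{C^1}\le\frac1n\qquad\text{for all }v\in\cS_n .
\]
If $\bom_n$ comes from $\mathcal F$, we also require that Proposition \ref{energy} applies. The map $\Gamma_n:\cS_n\to\cE_n$ is continuous for the uniform norm on $\cE_n$, and hence for $|\cdot|_1$, by compactness. We extend it to a continuous map $\Gamma_n:C^1(\oD,\R^L)\to\cE_n$.

This completes the inductive choice.

\subsection{Proof of Theorems \ref{main} and \ref{main2}}

\emph{Step 1: the fixed point.} With the product topology,
\[
\mathcal K=\prod_{k\ge1}\{|s_k|\le s_k^*\}\times\prod_{n>n_0}\{|t_n|\le t_n^*\}\times\prod_{n>n_0}\cE_n
\]
is a compact convex subset of a product of Banach spaces. For $(s,t,e)\in\mathcal K$ define $h$ by \eqref{h}, and put
\[
w=w[h],\qquad v_n=w[h-e_n].
\]
These solutions have $C^1$-norm at most $\delta_0$. Let $\pi_n$ be the radial retraction of $\mathbb T_n$ onto the closed ball of radius $t_n^*$. Define
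\begin{equation}\label{map}
s_k'=-J_kr[h](0),\qquad t_n'=\pi_n(t_n-\bJ_nv_n),\qquad e_n'=\Gamma_n(v_n).
\end{equation}
By \eqref{low} and \eqref{high}, this maps $\mathcal K$ into itself.

The map is continuous. Indeed, $h$ depends continuously on $(s,t)$ in $C^\infty(\oD)$. The map $r[h]$ is continuous in $|\cdot|_1$ and bounded in every $|\cdot|_n$, so it is continuous in $C^\infty(\oD)$. Finally, $v_n$ is continuous in $C^1(\oD)$, and $\bJ_nv_n$ is continuous by \eqref{interior}. Hence \eqref{map} has a fixed point, and from now on $(s,t,e)$ denotes it.

\emph{Step 2: $w$ is flat at $0$.} We have $w(0)=h(0)=0$. For $k\ge1$,
\[
J_kw(0)=J_kh(0)+J_kr[h](0)=s_k-s_k=0 .
\]
So $w$ is flat at $0$ by Lemma \ref{jets}.

\emph{Step 3: $v_n\in\cS_n$.} By Step 2, the function $w-\Theta_nt_n$ is flat at $0$. From \eqref{Theta}, \eqref{flat}, \eqref{apriori} and \eqref{diff} we get
\[
|t_n-\bJ_nv_n|\le|\bJ_n(w-\Theta_nt_n)|+|\bJ_n(w-v_n)|\le(C_nF_n+1)\,y_n^{n+1/2}=t_n^* .
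\]
So $\pi_n$ acts as the identity in \eqref{map}, and the equation $t_n'=t_n$ says that $\bJ_nv_n=0$. By Lemma \ref{jets}, $v_n$ vanishes to order $M_n$ at each gluing point. Thus $\mathcal T_j\nabla v_n=0$. Since $M_n\le n-1$, Taylor's formula together with \eqref{apriori} and \eqref{diff} gives
\[
|\nabla v_n|\le|\nabla w-\mathcal T_j\nabla w|+|z-jy_n|^{M_n-1}\le\Lambda_n|z-jy_n|^{M_n-1}
\]
for each $j$. Hence $v_n\in\cS_n$.

\emph{Step 4: the boundary values agree.} By Step 3 and Proposition \ref{glue},
\[
U_n=v_n+\hat\om_n+\psi_n(v_n)
\]
is an $\mathcal O$-valued solution. On $\pa D$ we have $v_n=h-e_n$ and $\hat\om_n+\psi_n(v_n)=\Gamma_n(v_n)=e_n$. Therefore
\[
U_n=h\quad\text{on }\pa D,\qquad\text{for every }n>n_0 .
\]
In particular $U_n$ is smooth on $\oD$. The maps $u=\Pi\circ w$ and $u_n=\Pi\circ U_n$ all solve \eqref{DP} with the datum $\gamma=\Pi\circ h|_{\pa D}\in\mathcal U$.

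\emph{Step 5: asymptotics.} Fix $\bom\in\mathcal L$, and let $n\to\infty$ through the indices with $\bom_n=\bom$. Property (1) of Theorem \ref{main} holds with $\xi_n^j=jy_n$, because $\lm_n\le y_n^3$.

Write $U_n=w_n+\hat\om_n$. By (iii) and (iv), $w_n\to w$ in $C^1(\oD)$. Since $w(0)=0$ and the gluing points tend to $0$, we have $|w_n|\le o(1)+C\sigma$. Put
\[
\Xi_n=\Pi(w_n+\hat\om_n)-\Pi(w_n)-\Pi(\hat\om_n).
\]
As $\Pi(0)=0$, estimate \eqref{tail} gives
\[
|\Xi_n|\le C|w_n||\hat\om_n|=o(1),\qquad
|\nabla\Xi_n|\le C\big(|\hat\om_n||\nabla w_n|+|w_n||\nabla\hat\om_n|\big)\le C\frac{\lm_n}\sigma+o(1)\frac{\lm_n}{\sigma^2}.
\]
Hence $\Xi_n\to0$ in $H^1\cap L^\infty$. Outside $B_{y_n/4}(\xi_n^j)$, the $j$-th rescaled bubble is $O(\lm_n/y_n^2)=o(1)$ in $C^1$, with or without its cut-off. Inside that ball, $\Pi(\hat\om_n)$ equals the $j$-th rescaled bubble. So $\Pi(\hat\om_n)$ differs from $\sum_j\om^j((\cdot-\xi_n^j)/\lm_n)$ by $o(1)$ in $C^1(\oD)$. This proves (2) for $\bom\in\mathcal L$.

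An arbitrary configuration is a $C^1(S^2)$-limit of members of $\mathcal L$. The uniform norm and the Dirichlet integral are invariant under rescaling, so a diagonal sequence gives (1) and (2) in general.

Property (3) follows from (1) and (2). Indeed, the gradients of $u$ and of the rescaled bubbles concentrate on asymptotically disjoint sets, and $u(p)=q$. So the integral of any smooth density that is quadratic in the gradient splits in the limit. Also $u_n(\xi_n^1+\lm_n\,\cdot)\to\om^1$ locally uniformly, which forces $\sup|\nabla u_n|\to\infty$. This proves Theorem \ref{main}.

Finally, if $\bom_n=(\om)$ with $\om\in\mathcal F$, Proposition \ref{energy} gives
\[
E(u_n)=E(U_n)<E(w)+E(\om)=E(u)+E(\om).
\]
This proves Theorem \ref{main2}. \qed

\section{The compactness criterion and the classical problems}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{iff}]
Suppose that $\om$ is a bubble. Theorem \ref{main}, with $q=\om(\infty)$, gives a sequence in some $\cM_C(\gamma)$ with unbounded gradient. So (b) implies (a).

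We recall the standard argument for the converse. Let $u_n\in\cM_C(\gamma)$. If the gradients are uniformly bounded, elliptic estimates give a subsequence that converges in $C^\infty(\oD)$. Otherwise we rescale at a maximum point of $|\nabla u_n|$ so that the maximum becomes $1$. By the $W^{2,p}$ estimates up to the boundary, a subsequence converges locally in $C^1$ to a non-constant solution $\om$ with finite Dirichlet integral. It is defined either on $\C$, or on a half-plane with constant boundary values.

In the first case $\om$ is a weak solution on $S^2$, since a point has zero capacity. Weak $W^{1,2}$ solutions with closed target are smooth by Rivi\`ere's theorem \cite{Riv}; for $\beta=0$ one can use the removable singularity theorem of \cite{SU}. So $\om$ is a bubble, contrary to (a).

The second case is excluded as in \cite{Le,We}. Take the half-plane to be the upper one. The Hopf differential $g(\pa\om,\pa\om)$ is holomorphic and integrable, and on the real axis it equals $-\frac14|\pa_2\om|_g^2$. By reflection it extends to an integrable entire function, so it vanishes. Hence $\nabla\om=0$ on the real axis, and the extension of $\om$ by a constant is a solution on $\C$. It is constant by unique continuation \cite{Ar}, a contradiction.
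\end{proof}

\begin{proof}[Proof of Corollary \ref{classical}]
For $k\ge1$, the rational function $\zeta^{-1}+\zeta^{-k}$ has degree $k$ and a simple zero at infinity. Let $\om_k$ be its composition with the inverse stereographic projection. This is a harmonic sphere of energy $4\pi k$, with $d\om_k(\infty)\ne0$, and $q=\om_k(\infty)$ does not depend on $k$.

For (1), apply Theorems \ref{main} and \ref{main2} with $\mathcal F=\{\om_k\}$. The homotopy class of an extension $u'$ of $\gamma$ is determined by the integer $\frac1{4\pi}\int_D(u'^*\alpha-u^*\alpha)$, where $\alpha$ is the area form. By the splitting used in Step 5, for the maps $u_n$ this integer is eventually $\sum_j\deg\om^j$. Using copies of $\om_1(\zeta)$ and $\om_1(\bar\zeta)$, we obtain every integer, including $0$.

For (2), orient the stereographic projection so that the maps $\om_k$ solve \eqref{Hsys}, and take $\mathcal F=\{\om_k-\om_k(\infty)\}$. Testing \eqref{Hsys} with $\om_k$ gives $E(\om_k)=\frac16\int|\nabla\om_k|^2=4\pi k/3$. Every unit sphere through the origin is the image of a rotation of $\om_1-\om_1(\infty)$. The Hausdorff convergence follows from properties (1) and (2) of Theorem \ref{main}.
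\end{proof}

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{core}}\label{app:core}

Let $M\ge4$ and $l=M-2$, so that $l<\mu<l+1$. Define $G_\mu f(\zeta)=\frac1{2\pi}\int_\C k(\zeta,\zeta')f(\zeta')\,dA(\zeta')$, where
\[
k(\zeta,\zeta')=
\begin{cases}
\log|\zeta-\zeta'|,&|\zeta'|\le1,\\[2pt]
\log|1-\zeta/\zeta'|+\real\sum_{j=1}^lj^{-1}(\zeta/\zeta')^j,&|\zeta'|>1 .
\end{cases}
\]
For $|\zeta'|\ge2\jz$ we have $|k|+\jz|\nabla_\zeta k|\le C(\jz/|\zeta'|)^{l+1}$. For $1<|\zeta'|<2\jz$ we have
\[
|k|+\jz|\nabla_\zeta k|\le C\Big(\frac{\jz}{|\zeta-\zeta'|}+\Big(\frac{\jz}{|\zeta'|}\Big)^l\Big).
\]
Integrating against $|\zeta'|^{\mu-2}$ gives $O(\jz^\mu)$ in both regions. The region $|\zeta'|\le1$ contributes at most logarithmic growth. So $G_\mu:Y_\mu\to X_\mu$ is bounded, and $\Delta G_\mu f=f$.

Since $|\nabla\om|\le C\jz^{-2}$, estimate \eqref{V} gives
\begin{equation}\label{gain}
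|V_\om G_\mu f|\le C\jz^{\mu-3}\|f\|_{Y_\mu}.
\end{equation}
Together with the interior $C^{1,1/2}$ estimate, this shows that $V_\om G_\mu$ is compact on $Y_\mu$.

Put $\mathcal D=\Delta-V_\om$, with domain $\{\va\in X_\mu:\Delta\va\in Y_\mu\}$. Then $\mathcal DG_\mu=1-V_\om G_\mu$ is Fredholm. So the range of $\mathcal D$ contains a closed subspace of finite codimension, on which $\mathcal D$ has a bounded right inverse. In particular the range of $\mathcal D$ is closed. If $\mathcal D$ is onto, we obtain $S$ by choosing preimages of a basis of a complement of that subspace. It remains to show that, for large $M$, any $\ell\in Y_\mu^*$ that annihilates the range of $\mathcal D$ is zero.

On compactly supported continuous functions, $\ell$ is given by a vector measure $\phi$ with $\int\jz^{\mu-2}\,d|\phi|<\infty$. It satisfies $\mathcal D^*\phi=0$, so it is a smooth function on $\C$. By conformal invariance, $\widehat{\mathcal D}=\jz^4\mathcal D$ extends to an elliptic operator on $S^2$ with smooth coefficients and scalar principal part. Taking adjoints with respect to the round measure, we have $\widehat{\mathcal D}^*\phi=0$ on $S^2\setminus\{\infty\}$. In the coordinate $x=1/\zeta$,
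\begin{equation}\label{decay}
\int_{|x|<1}|x|^{-\mu-2}|\phi|\,dA(x)<\infty .
\end{equation}
In particular $|x|^{-2}\phi$ is integrable near $x=0$. Cutting off test functions at this point then shows that $\widehat{\mathcal D}^*\phi=0$ on all of $S^2$. So $\phi$ is smooth on $S^2$, and by \eqref{decay} its derivatives of order less than $\mu$ vanish at $x=0$.

The kernel of $\widehat{\mathcal D}^*$ is finite-dimensional and does not depend on $\mu$. Its elements satisfy $|\Delta\phi|\le C(|\phi|+|\nabla\phi|)$ in local coordinates. By the strong unique continuation theorem \cite{Ar}, such a function vanishes identically if it is flat at one point. Hence the subspaces of the kernel whose elements vanish to order $j$ at $x=0$ decrease to $\{0\}$, and they equal $\{0\}$ from some $j$ on. For large $M$ we conclude that $\phi=0$.

Finally, let $f\in Y_\mu$. By \eqref{gain}, $V_\om G_\mu f$ is a limit in $Y_\mu$ of compactly supported continuous functions. Hence $\ell(f)=\ell(\mathcal DG_\mu f)+\ell(V_\om G_\mu f)=0$. \qed

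\subsection{Proof of Proposition \ref{energy}}\label{app:energy}

Here $K=1$, there is no cut-off, and the gluing point is $y<\min\{\frac12,y_0\}$. Write
\[
\om(\zeta)=2\real(a/\zeta)+O(|\zeta|^{-2}),\qquad0\ne a\in T_qN\otimes\C .
\]
Let $\langle\cdot,\cdot\rangle$ be the complex bilinear extension of $\Pi^*g$ at $0$, so that $\langle a,\bar a\rangle>0$. All estimates below are uniform in $v$ and $w$.

\emph{Step 1: the gradient of $w$ at $y$.} In this step only $O_y$ may depend on $y$. Put $\ell(z)=2\real(a/(z-y))$. Using $\bar z-1=1/(z-1)$ on $\pa D$, we find
\[
\sH\ell=2\real\frac{\bar a\,(z-1)}{y+(1-y)z},\qquad\pa\sH\ell=\frac{\bar a}{(y+(1-y)z)^2}.
\]
Since $|y+(1-y)z|\ge c(y+|z|)$ on $D$, we have $\|\sH\ell\|_{W^{1,4}}\le Cy^{-3/2}$.

On $\pa D$ we have $w-v=\om_\lm+\psi_\lm(v)$. The constant in \eqref{psi} does not depend on $y$, so
\[
\sH(w-v)=\lm\sH\ell+O(\lm)+O_y(\lm^2)\qquad\text{in }C^1(\oD).
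\]
By \eqref{delta-b} and $\nabla v(y)=0$, it follows that
\begin{equation}\label{b}
b:=\pa w(y)=\lm\Big(\frac{\bar a}{y^2(2-y)^2}+O(y^{-3/2})+O_y(\lm)\Big).
\end{equation}
It also follows that $w-v=O_y(\lm)$ in $C^1(\oD)$. By \eqref{interior}, the same bound holds in $C^2(B_{y/2}(y))$.

\emph{Step 2: reduction to a boundary integral.} Now $y$ is fixed, constants may depend on it, and $\lm\to0$. Put $r=\lm^{1/4}$ and $B=B_r(y)$. Since $\mu\ge10$, the quantities $r^\mu$, $\lm^3r^{-3}$ and $\lm^2r$ are all $o(\lm^2)$.

Subtracting a constant $2$-form from $\Pi^*\beta$ changes neither $E(U)-E(w)$ nor $E(\om)$. So we may assume that this form vanishes at $0$.

On $B$ we have $|U-\om_\lm|+r|\nabla(U-\om_\lm)|\le Cr^\mu$ and $|w|+|\nabla w|\le C\lm$. Hence
\begin{equation}\label{inside}
E(U;B)=E(\om_\lm;B)+o(\lm^2),\qquad E(w;B)=o(\lm^2).
\end{equation}

Outside $B$ we consider two triples:
\[
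(w_0,w_1,\Omega)=(w,U,D\setminus B)\qquad\text{and}\qquad(w_0,w_1,\Omega)=(0,\om_\lm,\C\setminus B).
\]
For each of them put $d=w_1-w_0$ and $f(t)=E(w_0+td;\Omega)$. On $\Omega$,
\[
|d|+|z-y||\nabla d|\le C\lm/|z-y|,\qquad|\nabla(w_0+td)|\le C/|z-y| .
\]
Therefore $|f'''|\le C\lm^3\int_\Omega|z-y|^{-5}\le C\lm^3r^{-3}$ on $[0,1]$. The trapezoid rule gives
\[
f(1)-f(0)=\tfrac12\big(f'(0)+f'(1)\big)+o(\lm^2).
\]
Both $w_0$ and $w_1$ are critical points of $E$, so $f'(0)$ and $f'(1)$ are boundary terms. There is no contribution from $\pa D$, where $U=w$, or from infinity. On $\pa B$ we may freeze the coefficients at $0$, with an error $O(\lm^3r^{-3})$. If $\nu$ is the unit normal of $\pa B$ pointing towards $y$, we obtain
\[
f(1)-f(0)=\frac12\int_{\pa B}\langle\pa_\nu w_0+\pa_\nu w_1,\,w_1-w_0\rangle+o(\lm^2).
\]
We subtract this identity for the second triple from the one for the first, replace $U$ by $\om_\lm$ on $\pa B$, and use \eqref{inside}. Since $\int_{\pa B}\langle\pa_\nu w,w\rangle=O(\lm^2r)$, the result is
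\begin{equation}\label{flux}
E(U)-E(w)-E(\om)=\frac12\int_{\pa B}\big(\langle\pa_\nu w,\om_\lm\rangle-\langle\pa_\nu\om_\lm,w\rangle\big)+o(\lm^2).
\end{equation}

\emph{Step 3: evaluation.} Put $\ell_b(z)=2\real(b(z-y))$. On $\pa B$,
\[
\om_\lm=\lm\ell+O(\lm^2r^{-2}),\qquad w=w(y)+\ell_b+O(\lm r^2),
\]
and these expansions may be differentiated once at the cost of a factor $r^{-1}$. We have $\pa_\nu\ell=\ell/r$ and $\pa_\nu\ell_b=-\ell_b/r$, and $\ell$ has mean zero on $\pa B$. So the right-hand side of \eqref{flux} equals
\[
-\frac\lm r\int_{\pa B}\langle\ell,\ell_b\rangle+o(\lm^2)=-4\pi\lm\real\langle a,b\rangle+o(\lm^2).
\]
By \eqref{b},
\[
E(U)-E(w)-E(\om)=-4\pi\lm^2\Big(\frac{\langle a,\bar a\rangle}{y^2(2-y)^2}+O(y^{-3/2})+o(1)\Big).
\]
The constant in $O(y^{-3/2})$ depends only on $\om$ and $\Lambda$. The bracket is therefore positive if first $y$, and then $\lm$, is taken small. \qed

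\end{document}
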